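\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\F{\mathbb F}
\def\cO{\mathcal O}\def\cH{\mathcal H}\def\cS{\mathcal S}\def\cE{\mathcal E}
\def\fg{\mathfrak g}\def\fp{\mathfrak p}\def\fu{\mathfrak u}\def\fm{\mathfrak m}
\def\gl{\mathfrak{gl}}\def\GL{{\rm GL}}
\def\tn{\widetilde\nabla}\def\bw{\overline w}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\aut}{aut}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\coker}{coker}

\begin{document}

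\title{Motivic and DAHA superpolynomials\\ of plane curve singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the conjecture of Cherednik and Philipp that the DAHA
superpolynomial of an algebraic knot counts modules over the
corresponding plane curve singularity, in every rank and over every
finite field. Following the treatment of Kac polynomials by Hausel,
Letellier and Rodriguez-Villegas, we attach a leg to the modules, so
that their count becomes a symmetric function, and apply an arithmetic
Fourier transform. It turns out that blowing down acts on this
symmetric function by the nabla operator. We deduce a cabling formula
for singularities with any number of branches.
\end{abstract}

\section{The main results}\label{results}

Let $k=\F_q$ and let $R$ be a plane curve singularity over $k$: that
is, a reduced one-dimensional quotient of $k[[x,y]]$, with maximal
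ideal $\fm$. We assume that the branches are rational, so that the
normalization is $\tilde R=k[[s_1]]\times\dots\times k[[s_b]]$. Fix
positive integers $c_1,\dots,c_b$ and put
$\Omega=\bigoplus_i k[[s_i]]^{c_i}$. An $R$-submodule $M\subset\Omega$
is {\it standard} if $\tilde RM=\Omega$. There are finitely many of
these, since each contains the conductor times $\Omega$. When $b=1$
and $c_1=c$, the {\it motivic superpolynomial} of $R$ in rank $c$ is
\begin{equation}\label{mot}
\cH^{\rm mot}_{R,c}(t,a):=\sum_{M\ {\rm standard}}t^{\dim\Omega/M}
\prod_{j=c}^{\dim (M/\fm M)-1}(1+aq^j).
\end{equation}

The complex branch with the same Newton pairs as $R$ has an iterated
torus knot as its link. Cherednik and Danilenko \cite{CD} used double
affine Hecke algebras to attach to this knot, coloured by the one-row
partition $(c)$, a polynomial $\cH^{\rm DAHA}_{R,c}(q,t,a)$. Its
definition, recalled in \S\ref{final}, makes no reference to modules.
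Our aim is to prove the following conjecture, which we state in the
variables of \cite{survey}.

\begin{conjecture}[{\rm Cherednik--Philipp \cite{CP1,CP2}}]\label{conj}
For every unibranch $R$ and every $c\geq1$,
$$
\cH^{\rm mot}_{R,c}(t,a)=\cH^{\rm DAHA}_{R,c}(q,t,a).
$$
\end{conjecture}

For torus knots and $c=1$ this follows from Mellit's rational shuffle
theorem \cite{toric}, together with \cite{GN,hikita}. Gorsky, Mazin and
Oblomkov \cite{GMO} treated the compactified Jacobians of generic
curves with Puiseux exponents $(nd,md,md+1)$. For arbitrarily many
Newton pairs the closest result we know is due to Kivinen and Tsai
\cite{KT}. Building on Waldspurger's work on Shalika germs, they
computed the rank one count at $t=1$, under a tameness assumption, in
terms of the elliptic Hall algebra.

We borrow our method from the proof of Kac's positivity conjecture by
Hausel, Letellier and Rodriguez-Villegas \cite{HLV}. They attach legs to
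a quiver, which refines the Kac polynomial to the Frobenius character
of a Weyl group representation. They compute the whole character by an
arithmetic Fourier transform, and extract the isotypical component they
need only at the end. In our setting a leg is a flag in a fibre of $M$.

Choose the coordinates so that neither $x$ nor $y$ vanishes on a branch.
For an endomorphism $\gamma$ of a finite dimensional $k$-vector space
$W$ put
$$
H_\gamma=H(W,\gamma):=\sum X_1^{\dim W_1/W_0}X_2^{\dim W_2/W_1}\cdots,
$$
where the sum is over the $\gamma$-stable flags
$0=W_0\subseteq W_1\subseteq\cdots$ with union $W$. Define
\begin{equation}\label{fR}
f_R:=\sum_{M\ {\rm standard}}t^{\dim\Omega/M}\,H(M/xM,y).
\end{equation}
This is a symmetric function in $X$. It depends on $x$ and the $c_i$,
but not on the choice of $y$. For $b=1$, the polynomial \eqref{mot} is
read off from its hook components. In plethystic notation,
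\eqref{uspec} below gives
\begin{equation}\label{hook}
f_R[1-u]=(u)_c\,\cH^{\rm mot}_{R,c}(t,-u),\qquad
(u)_c:=\prod_{j=0}^{c-1}(1-q^ju).
\end{equation}

The advantage of $f_R$ is that it satisfies a recursion. Let
$\nabla_{q,t}$ be the operator which multiplies the modified Macdonald
polynomial $\tilde H_\lambda(X;q,t)$ by $q^{n(\lambda')}t^{n(\lambda)}$,
and let $\omega$ be the involution corresponding to the sign character.
On symmetric functions of degree $n$ put
$$
\tn:=q^{\binom n2}\,\omega\,\nabla_{q^{-1},t}\,\omega .
$$
Write $\cO=k[[x]]$ and $K=k((x))$. Our first result describes one
blow-down.

\begin{theorem}\label{blow}
For every $\gamma\in\gl_n(\cO)$ we have
$$
\sum_M t^{\dim\cO^n/M}\,H(M/xM,x\gamma)=\tn H_{\gamma\bmod x},
$$
where $M$ runs over the $x\gamma$-stable lattices with
$\cO[\gamma]M=\cO^n$.
\end{theorem}

If $\gamma\bmod x$ is regular semisimple and Frobenius permutes its
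eigenvalues with cycle type $\lambda$, then $H_{\gamma\bmod x}=p_\lambda$.
The left hand side is then the count for $n$ concurrent lines twisted
by an element of the Weyl group. So, as in \cite{HLV}, the twisted
regular semisimple counts determine all the others.

To state the general recursion, define the {\it slope} of a branch to be
$\ord y/\ord x$. For a slope $\mu=m/d$ in lowest terms choose integers
$\alpha,\beta$ with $\alpha d+\beta m=1$, and put
\begin{equation}\label{sz}
s=x^\alpha y^\beta,\quad z=y^d/x^m,\qquad\text{so that}\qquad
x=s^dz^{-\beta},\quad y=s^mz^\alpha .
\end{equation}
The branches of slope $\mu$ on which $z$ takes the value
$\zeta\in k^\times$ form a plane curve singularity $R_{\mu,\zeta}$ with
coordinates $(s,z-\zeta)$. We keep the same $c_i$ on its branches and
let $s$ play the role of $x$. Let $\kappa_\mu$ be the sum of
$c_i\ord_i(x)/d$ over the branches of slope $\mu$, and put
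\begin{equation}\label{delta}
\delta:=\sum_{\mu=m/d}\tfrac12\left(\kappa_\mu^2dm-\kappa_\mu d-\kappa_\mu m+\kappa_\mu\right)
+\sum_{\mu=m/d\,<\,\mu'=m'/d'}\kappa_\mu\kappa_{\mu'}\,m\,d'.
\end{equation}
Fix $N\geq1$ and write $\rho f:=f[(1-t)(X_1+\dots+X_N)]$. For a
symmetric polynomial $g$ in $N$ variables, let $\Phi_\mu(g)$ be the
corresponding element of slope $\mu$ in the spherical double affine
Hecke algebra of $\GL_N$ (see \S\ref{daha}).

\begin{theorem}\label{main}
Let $\mu_1<\dots<\mu_p$ be the slopes of $R$ and put
$g_i=\prod_\zeta\rho f_{R_{\mu_i,\zeta}}$. Then
$$
\rho f_R=q^{\delta}\,\Phi_{\mu_1}(g_1)\cdots\Phi_{\mu_p}(g_p)\cdot1 .
$$
\end{theorem}

Iterating the passage from $R$ to the $R_{\mu,\zeta}$ resolves the
singularity, and produces a finite tree labelled by slopes.

\begin{corollary}\label{cor}
(i) The coefficients of $f_R$ are polynomials in $q$ and $t$ which
depend only on the tree of slopes and the ranks $c_i$.

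(ii) Conjecture~\ref{conj} holds in every rank and over every finite
field.
\end{corollary}

\begin{remark}
1. For $c_i=1$, the symmetric function $f_R$ is closely related to those
studied in \cite{hikita,KT,KTr}. Theorem~\ref{main} is a
$t$-deformation of the recursion of \cite{KT}. Its proof uses neither
Shalika germs nor the shuffle theorem. The main external inputs are
Mellit's Theorem~\ref{mellit} and the results of Cherednik listed in
\S\ref{daha}.

2. For nilpotent $\gamma\bmod x$, the right hand side of
Theorem~\ref{blow} is, up to a change of variables and $\omega$, one of
the functions whose Schur positivity is proved in \cite{GKQZ}.

3. We count submodules of $\Omega$, not ideals of $R$. The conjectural
relation between the two counts \cite{survey,KTr} is not proved here.
Neither is the positivity of the coefficients of \eqref{mot}. For
$b>1$ we do not compare Theorem~\ref{main} with other DAHA
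presentations of links.
\end{remark}

\section{Proof of Theorem \ref{blow}}

\subsection{Preliminaries}

Let $\Lambda_n$ denote the symmetric functions of degree $n$ with
coefficients in $\Q((t))$. We use the notation of \cite{macdonald}, and
put $G=\GL_n(k)$ and $D=(q-1)(1-t)$.

The function $H_\gamma$ does not change if we add a scalar to $\gamma$
or invert it. It is multiplicative on direct sums of operators with
coprime characteristic polynomials. For nilpotent $\theta$, the function
$H_\theta$ is a modified Hall--Littlewood polynomial. As $\theta$ runs
over the nilpotent classes of $\gl_n(k)$ these form a basis of
$\Lambda_n$, and \cite[\S3.1]{HLV}
\begin{equation}\label{uspec}
H_\theta[1-u]=(u)_{\dim\coker\theta}.
\end{equation}
Taking the coefficient of $u^n$ shows that $\langle H_\theta,e_n\rangle$
equals $q^{\binom n2}$ if $\theta=0$ and vanishes otherwise.

Call a flag {\it strict} for $\theta$ if
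$\theta W_a\subset W_{a-1}$ for all $a$. By definition $H_\theta[X+Y]$
is the sum of $H(U,\theta)[X]\,H(W/U,\theta)[Y]$ over the stable
subspaces $U$. Pairing with products of the $e_j$ therefore gives
\begin{equation}\label{strict}
\omega H_\theta=\sum_{\text{strict flags}}\ \prod_a q^{\binom{n_a}2}X_a^{n_a},
\qquad n_a=\dim W_a/W_{a-1}.
\end{equation}

Fix a non-trivial additive character $\psi$ of $k$. The stabilizer of a
flag in $\gl_n(k)$ is the orthogonal, for the trace form, of the space of
those $\theta$ for which the flag is strict. That space has dimension
$\binom n2-\sum_a\binom{n_a}2$. Hence the Fourier transform acts on
the leg by the sign character:
\begin{equation}\label{fourier}
H_\gamma=q^{-\binom n2}\sum_{\theta\ {\rm nilpotent}}\psi(\Tr\theta\gamma)\,\omega H_\theta
\qquad\text{for all }\gamma\in\gl_n(k).
\end{equation}

Let $\fu$ be a space of strictly upper triangular matrices which is
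spanned by matrix units and normalized by the upper triangular group.
Let $E$ be the set of positions $i<j$ that do not occur in $\fu$, and put
$$
L_\fu(Y;q):=\sum_{b\in\Z_{>0}^n}q^{\#\{(i,j)\in E\,:\,b_i>b_j\}}\,Y_{b_1}\cdots Y_{b_n}.
$$
This is a unicellular LLT polynomial. The next lemma is well known.

\begin{lemma}\label{llt}
We have\/
$|\fu|^{-1}\sum_{\theta\in\fu}H_\theta[Y]=L_\fu(Y;q)=q^{|E|}\,\omega L_\fu(Y;q^{-1})$.
\end{lemma}

\begin{proof}
The orbits of the upper triangular group on flags are indexed by the
words $b$. The orbit of $b$ contains the coordinate flag whose $a$-th
step is spanned by the basis vectors with $b_i\leq a$, and it has
$q^{\#\{i<j\,:\,b_i>b_j\}}$ elements. An element of $\fu$ preserves this
flag exactly when its entries with $b_i>b_j$ vanish. This gives the
first equality.

The same count for strict flags, together with \eqref{strict}, shows
that $\omega L_\fu$ is given by the same sum with $b_i\geq b_j$ in place
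of $b_i>b_j$. Reversing the order of any finite set of variables gives
the second equality.
\end{proof}

We also need the analogue of Hua's formula for the projective line.

\begin{theorem}[{\rm Mellit \cite[\S5]{mellit}}]\label{mellit}
Let $o_1,\dots,o_r$ be distinct rational points of\/ $\mathbb P^1$. Then
$$
\sum_{(\cE,\theta)}\frac{t^{-\deg\cE}}{|\Aut(\cE,\theta)|}\prod_{i=1}^rH_{\theta(o_i)}[X^{(i)}]
=\sum_{|\lambda|=n}\frac{\prod_i\tilde H_\lambda(X^{(i)};q,t)}{\prod(q^{a+1}-t^l)(q^a-t^{l+1})}.
$$
Here $\cE$ runs over the bundles of rank $n$ without subbundles of
positive degree, $\theta$ is a nilpotent endomorphism of $\cE$, and $a,l$
are the arm and leg lengths of the cells of $\lambda$.
\end{theorem}

For $r=2$ the right hand side is $h_n[XY/D]$, by the Cauchy identity
\cite{GH}. At $t=0$ this says that
\begin{equation}\label{cauchy}
\frac1{|G|}\sum_{\theta\ {\rm nilpotent}}H_\theta[X]H_\theta[Y]=h_n\left[\frac{XY}{q-1}\right].
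\end{equation}

\subsection{Lattices generating a filtration}\label{filt}

Let $V$ be a finite dimensional $K$-vector space with an endomorphism
$y$, and let $\mu=m/d>0$ be in lowest terms. A {\it $\mu$-filtration} is
a decreasing sequence of $\cO$-lattices $F^j$, $j\in\Z$, with
$$
xF^j=F^{j+d},\qquad yF^j\subset F^{j+m}.
$$
Then $\gr F$ is a graded $k[x^{\pm1},y]$-module. For a $y$-stable lattice
$M$ put
$$
F^j(M):=\sum_{a\in\Z,\ b\geq0,\ ad+bm\geq j}x^ay^bM.
$$
If all eigenvalues of $y$ have valuation at least $\mu$, then $y^d/x^m$
is integral over $\cO$, and so $F(M)$ is a $\mu$-filtration. By
Nakayama's lemma, $F(M)=F$ if and only if $M\subset F^0$ and the image
of $M$ in $\gr^0F$ generates $\gr F$ over $k[x^{\pm1},y]$. Define
$$
w(F):=\sum_{M\,:\,F(M)=F}t^{\dim F^0/M}H(M/xM,y).
$$

\begin{proposition}\label{graded}
The function $w(F)$ depends only on the graded module $\gr F$.
\end{proposition}

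The proof is the successive approximation of Goresky, Kottwitz and
MacPherson \cite{GKM}. The condition that $M$ generates takes the place
of their regularity assumption on the leading term of $y$.

\begin{proof}
Choose a basis of $V$ adapted to $F$. This identifies $V$ with the
completion of $\gr F$, where $x$ has degree $d$. Let $\fg_j$ be the space
of $K$-linear endomorphisms that are homogeneous of degree $j$. Put
$\fg^j=\prod_{i\geq j}\fg_i$ and $U=1+\fg^1$. Let $y_0\in\fg_m$ be the
leading term of $y$.

A {\it flagged lattice} is a lattice $M$ with a flag in $M/xM$. Any two
periodic lattice chains have a common adapted basis. So every $U$-orbit
of flagged lattices contains exactly one graded member, namely the
common associated graded. The following are constant on an orbit: the
condition $M\subset F^0$, the colength, the image of $M$ in $\gr^0F$,
and the dimensions of the flag.

Fix a graded flagged lattice $M\subset F^0$ whose part of degree $0$
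generates $\gr F$. Let $\fp$ be the algebra of endomorphisms preserving
$M$ and its flag, and put $P=U\cap\fp$. It suffices to show that
$$
\#\{g\in U/P\;:\;g^{-1}yg\in\fp\}
$$
depends only on $y_0$. This number is zero unless $y_0\in\fp$, so we
assume that $y_0\in\fp$.

We claim that for $j\geq1$ the map
\begin{equation}\label{ad}
[y_0,\cdot\,]:\ \fg_j/\fp_j\longrightarrow\fg_{j+m}/\fp_{j+m}
\end{equation}
is surjective. The trace form puts $\fg_i$ and $\fg_{-i}$ in perfect
duality. Let $\theta\in\fg_{-j-m}$ be orthogonal to $[y_0,\fg_j]$ and to
$\fp_{j+m}$. The first condition says that $\theta$ commutes with $y_0$.
To use the second, take a homogeneous basis adapted to the flagged
lattice. Then $\fp$ is spanned by matrices $x^aE_{il}$, and of two dual
matrices $x^aE_{il}$ and $x^{-a}E_{li}$ at least one lies in $\fp$.
Hence $\theta\in\fp$. Now $\theta$ preserves $M$ and lowers degrees,
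while $M$ has no part of negative degree. So $\theta$ kills the part of
degree $0$ of $M$. As this part generates $\gr F$, we get $\theta=0$,
which proves the claim.

Let $Z_j$ be the set of $g\in U/(1+\fg^j)P$ with
$g^{-1}yg\in\fp+\fg^{j+m}$. Then $Z_1$ is a point, and for large $j$ the
set $Z_j$ is the one we are counting. The lifts of $g\in Z_j$ are the
$g(1+\xi)$ with $\xi\in\fg_j/\fp_j$. Such a lift lies in $Z_{j+1}$
exactly when $\xi$ has a prescribed image under \eqref{ad}. By the
claim, every fibre of $Z_{j+1}\to Z_j$ has as many elements as the
kernel of \eqref{ad}, which depends only on $y_0$.
\end{proof}

\subsection{Counting lattices by Fourier transform}

For a class function $h$ on $\gl_n(k)$ define
$$
(Ah)(\gamma_0):=\int\sum_{M\subset\cO^n,\ \gamma M\subset M}
t^{\dim\cO^n/M}\,h(\gamma|_{M/xM})\,d\gamma .
$$
Here $M$ runs over lattices, and the integral is the average over the
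lifts $\gamma\in\gl_n(\cO)$ of $\gamma_0$. Similarly, for $\epsilon=0,1$ put
$$
S_\epsilon(\gamma_0):=\int\sum_{M\subset\cO^n,\ x^\epsilon\gamma M\subset M}
t^{\dim\cO^n/M}\,H(M/xM,x^\epsilon\gamma)\,d\gamma ,
$$
so that $S_0=AH$. In this section we prove the averaged form of
Theorem~\ref{blow}.

\begin{proposition}\label{average}
We have $S_1=\tn S_0$.
\end{proposition}

A {\it type} is a sequence of $n$ pairs
$(l_i,a_i)\in\Z_{\geq0}\times\Z_{>0}$, weakly increasing in the
lexicographic order. Its weight is
${\rm wt}=\prod_it^{l_i}X_{a_i}$. Put
$$
v_{ij}:=l_i-l_j+[a_i>a_j],
$$
where the bracket is $1$ if the condition holds and $0$ otherwise. We
write $v_+=\max(v,0)$.

Let $Q\subset G$ be the parabolic subgroup supported on the positions
with $v_{ij}\leq0$, that is, $(l_i,a_i)\leq(l_j,a_j)$. Let $\fu$ be spanned
by the positions with $v_{ji}\geq2$, that is, $(l_i+1,a_i)<(l_j,a_j)$.
It is normalized by $Q$, and Lemma~\ref{llt} applies to it. We have
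\begin{equation}\label{Q}
|Q|=q^{\binom n2}(q-1)^n\aut(q),
\end{equation}
where $\aut(q)$ is the product of the $q$-factorials of the
multiplicities of the pairs in the type.

The following is a form of a theorem of Carlsson and Mellit \cite{CM}.
We derive it from Theorem~\ref{mellit} by their method of counting
bundles, in order to fix the conventions.

\begin{lemma}\label{CM}
With $\nabla_{q,t}$ acting on $X$, we have
$$
\omega_X\nabla_{q,t}\,h_n[XY/D]=\sum_{\rm types}{\rm wt}\cdot
\frac{L_\fu(Y;q)}{(q-1)^n\aut(q^{-1})}.
$$
\end{lemma}

\begin{proof}
Apply Theorem~\ref{mellit} to the points $0,\infty,1$, with the
variables $X$ at $0$ and $Y$ at $\infty$. Pair the third set of
variables with $e_n$ and apply $\omega_X$. Since
$\langle\tilde H_\lambda,e_n\rangle=q^{n(\lambda')}t^{n(\lambda)}$
\cite{GH}, the sum over $\lambda$ becomes the left hand side of the
lemma. On the other side we get the condition $\theta(1)=0$ and a factor
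$q^{\binom n2}$. By \eqref{strict} we also get a strict flag at $0$,
weighted by $q^{\#\{i<j\,:\,a_i=a_j\}}$.

Bundles $\bigoplus\cO_{\mathbb P^1}(-l_i)$ with a flag at $0$ are
classified by types. The $(i,j)$ entry of an endomorphism is a
polynomial of degree at most $l_j-l_i$.

An automorphism preserves the flag when its entries with $a_i>a_j$
vanish at $0$. So evaluation at $\infty$ maps the automorphism group
onto $Q$, with a kernel of order $q^{\sum(-v_{ij})_+}$.

The entries of $\theta$ vanish at $1$, and also at $0$ when
$a_i\geq a_j$. Such a $\theta$ is automatically nilpotent. Evaluation at
$\infty$ maps the space of these $\theta$ onto $\fu$, with a kernel of
order $q^{\sum(v_{ij}-2)_+}$.

Since $v_{ij}+v_{ji}=[a_i\neq a_j]$, we have
$$
\sum_{i,j}(v_{ij}-2)_+-\sum_{i,j}(-v_{ij})_+
=-\dim\fu-\#\{i<j\,:\,a_i=a_j,\ l_i\neq l_j\}.
$$
By Lemma~\ref{llt}, the type therefore contributes
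${\rm wt}\cdot q^{\binom n2+e}L_\fu(Y;q)/|Q|$, where $e$ is the number of
$i<j$ with $(l_i,a_i)=(l_j,a_j)$. We conclude by \eqref{Q} and
$\aut(q^{-1})=q^{-e}\aut(q)$.
\end{proof}

Each coefficient in Lemma~\ref{CM} is a rational function of $q$, and
the identity holds for all prime powers. So we may replace $q$ by
$q^{-1}$. This turns $h_n[XY/D]$ into $(-q)^ne_n[XY/D]$, and we obtain
\begin{equation}\label{CMinv}
\omega_X\nabla_{q^{-1},t}\,e_n[XY/D]=\sum_{\rm types}{\rm wt}\cdot
\frac{L_\fu(Y;q^{-1})}{(q-1)^n\aut(q)}.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{average}]
Types also classify the $\GL_n(\cO)$-orbits of flagged lattices in
$\cO^n$. The standard representative is $\bigoplus x^{l_i}\cO$, with the
$i$-th basis vector entering the flag at step $a_i$. A matrix preserves
it exactly when its $(i,j)$ entry has valuation at least $v_{ij}$ for
all $i,j$. Hence the orbit maps onto $G/Q$, with fibres of size
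$q^{\sum(v_{ij}-1)_+}$.

Consider a flagged lattice over $gQ$. It can be stable under
$x^\epsilon\gamma$ only if $g^{-1}\gamma_0g$ vanishes at the positions
with $v_{ij}>\epsilon$. In that case it is stable for a proportion
$q^{-\sum(v_{ij}-\epsilon-1)_+}$ of the lifts $\gamma$.

For $\epsilon=0$ the two powers of $q$ cancel. We are left counting
$\gamma_0$-stable flags with steps indexed by the pairs $(l,a)$, so
$$
S_0(\gamma_0)=H_{\gamma_0}[X/(1-t)].
$$
For $\epsilon=1$ the product of the two powers is $|\fu|$, and the
condition on $g^{-1}\gamma_0g$ is that it be orthogonal to $\fu$. So
$$
S_1(\gamma_0)=\sum_{\rm types}{\rm wt}\sum_{gQ\in G/Q}\ \sum_{\theta\in g\fu g^{-1}}\psi(\Tr\theta\gamma_0).
$$

By these formulas and \eqref{fourier}, we can write
$S_\epsilon(\gamma_0)=\sum_\theta\psi(\Tr\theta\gamma_0)\hat S_\epsilon(\theta)$
with class functions $\hat S_\epsilon$ on the nilpotent cone. Put
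$$
C_\epsilon:=\frac1{|G|}\sum_\theta\hat S_\epsilon(\theta)H_\theta[Y].
$$
By \eqref{cauchy} we have $C_0=q^{-\binom n2}e_n[XY/D]$. On the other hand
$|\fu|=q^{\binom n2-|E|}$, so Lemma~\ref{llt}, \eqref{Q} and
\eqref{CMinv} give
$$
C_1=\sum_{\rm types}{\rm wt}\cdot\frac{|\fu|}{|Q|}L_\fu(Y;q)
=\sum_{\rm types}{\rm wt}\cdot\frac{\omega_YL_\fu(Y;q^{-1})}{(q-1)^n\aut(q)}
=\omega_Y\omega_X\nabla_{q^{-1},t}\,e_n[XY/D].
$$
The operators $\omega_X$ and $\omega_Y$ agree on $e_n[XY/D]$. Hence
$C_1=\tn C_0$. As the $H_\theta[Y]$ form a basis, we get
$\hat S_1=\tn\hat S_0$, and so $S_1=\tn S_0$.
\end{proof}

\subsection{End of the proof}

The left hand side of Theorem~\ref{blow} is $w(F)$ for the
$1$-filtration $F^j=x^j\cO^n$ and $y=x\gamma$. By
Proposition~\ref{graded} it is a class function $h$ of $\gamma\bmod x$.
Group the lattices $M$ in the definition of $S_1$ according to the
$\gamma$-stable lattice $\cO[\gamma]M$. This gives $S_1=Ah$. By
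Proposition~\ref{average},
$$
Ah=\tn S_0=A(\tn H).
$$
The operator $A$ is the identity modulo $t$, so it is invertible. Hence
$h=\tn H$. \qed

\section{Superpolynomials of plane curve singularities}

\subsection{Preliminaries}\label{daha}

Let $\cS$ be the ring of symmetric Laurent polynomials in
$X_1,\dots,X_N$. It has a basis of Macdonald polynomials
$P_\lambda(X;q,t)$, indexed by the dominant $\lambda\in\Z^N$. Put
$\eta_\lambda=(q^{-\lambda_i}t^{i-1})_{i=1}^N$ and define
$$
\{g\}:=g(\eta_0),\qquad (g,P_\lambda):=g(\eta_\lambda)\{P_\lambda\},\qquad
\Gamma P_\lambda:=\prod_iq^{-\binom{\lambda_i}2}t^{(i-1)\lambda_i}\cdot P_\lambda .
$$
The bilinear form $(\,,)$ is symmetric
\cite[VI (4.14), (6.6)]{macdonald}. As $\lambda$ runs over partitions,
the points $\eta_\lambda$ are Zariski dense and $\{P_\lambda\}\neq0$. So an
element of $\cS$ that is orthogonal to all symmetric polynomials is
zero. We write $\dagger$ for the adjoint, and note that
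$\{T\cdot1\}=\{T^\dagger\cdot1\}$.

We use two results of Cherednik \cite[Chapter 3]{book}. They hold for
$q$ an indeterminate or a prime power, compatibly with specialization.

\smallskip
(a) The spherical double affine Hecke algebra is an algebra of operators
on $\cS$ which contains the multiplication operators. It is stable under
$\dagger$ and under conjugation by $\Gamma$.

(b) The difference Macdonald--Mehta identity \cite{mehta} holds:
$(\Gamma g,\Gamma g')=\{\Gamma(gg')\}$ for all $g,g'\in\cS$.
\smallskip

Let $\Phi_0(g)$ be multiplication by $g$. By the Euclidean algorithm, the
rules
\begin{equation}\label{rules}
\Phi_{\mu+1}(g)=\Gamma\,\Phi_\mu(g)\,\Gamma^{-1}\quad(\mu\geq0),\qquad
\Phi_{1/\mu}(g)=\Phi_\mu(g)^\dagger\quad(\mu>0)
\end{equation}
define $\Phi_\mu(g)$ for all rational $\mu\geq0$. The only compatibility
required is that $\Phi_1(g)$ be self-adjoint, and this follows from (b).

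These are the usual operators. Up to rescaling the generators by
monomials in $q$ and $t$, conjugation by $\Gamma$ is Cherednik's
automorphism $\tau_-$, and its conjugate by $\dagger$ is $\tau_+$. So for
homogeneous $g$, the operator $\Phi_{m/d}(g)$ is, up to a monomial, the
image of $g(X)$ under a lift of a matrix in ${\rm SL}_2(\Z)$ with first
column $(d,m)$.

Finally, $\omega\tilde H_\lambda(X;q^{-1},t)$ is proportional to
$\tilde H_\lambda(X;q,t^{-1})$, and $\rho$ sends the latter to a multiple
of $P_\lambda$ \cite{GH} (to zero if $\lambda$ has more than $N$ parts).
Comparing eigenvalues, we find that
\begin{equation}\label{rho}
\rho\,\tn=q^{\binom n2}\,\Gamma\rho\quad\text{on }\Lambda_n .
\end{equation}
Note also that $\{\rho f\}=f[1-t^N]$.

\subsection{Newton polygons}

Let $V$ be a $K$-vector space of dimension $n$, and let $y$ be an
automorphism of $V$ with integral eigenvalues. Decompose
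$V=\bigoplus_\mu V_\mu$ according to the valuations $\mu\geq0$ of the
eigenvalues, which we call the slopes. Let $B_\mu$ be the $\cO$-algebra
of endomorphisms of $V_\mu$ generated by the monomials $x^ay^b$ with
$a,b\in\Z$ and $a+b\mu\geq0$. In the notation of \eqref{sz} we have
$B_\mu=\cO[s,z^{\pm1}]$, which is finite over $\cO$. Put
$B=\prod_\mu B_\mu$.

A {\it toric lattice} is a $B$-stable lattice $L=\bigoplus L_\mu$ in $V$.
Put $W_\mu=L_\mu/sL_\mu$ and $\kappa_\mu=\dim W_\mu$, so that
$\dim V_\mu=d\kappa_\mu$. Define $\delta(L)$ by \eqref{delta}, and set
$$
w(L):=\sum_{yM\subset M,\ BM=L}t^{\dim L/M}H(M/xM,y),\qquad
\bw(L):=q^{-\delta(L)}\rho\,w(L).
$$
Let $\Psi(L)$ be the product of the operators $\Phi_\mu(\rho H(W_\mu,z))$,
with the slopes increasing from left to right. The aim of this section
is the following formula.

\begin{theorem}\label{newton}
For every toric lattice $L$ we have $\bw(L)=\Psi(L)\cdot1$.
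\end{theorem}

Each of the two rules \eqref{rules} has a counterpart for lattices.

\smallskip
{\it Shearing.} Let $L^+$ be the lattice $L$ with $y$ replaced by $xy$.
This adds $1$ to every slope, and changes neither $B$ nor the $W_\mu$. An
$xy$-stable lattice $M$ generates $L$ over $B$ exactly when the
$y$-stable lattice $\cO[y]M$ does. Applying Theorem~\ref{blow} to each
such $y$-stable lattice gives
\begin{equation}\label{shear}
w(L^+)=\tn w(L),\qquad \bw(L^+)=\Gamma\,\bw(L).
\end{equation}
The second formula uses \eqref{rho} and $\delta(L^+)=\delta(L)+\binom n2$.

In particular, take $L=W\otimes_k\cO$ and $y=x^rz$, with $r\geq0$ an
integer and $z\in\GL(W)$ unipotent. Then $w(L)=\tn^rH(W,z)$. So for each
$r$, the functions $w(L)$ with $L$ of slope $r$ and rank $n$ span
$\Lambda_n$.

\smallskip
{\it Transposing.} Suppose that all slopes are positive. Then $V$ is also
a finite dimensional $k((y))$-vector space. Let $L^T$ be the lattice $L$
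with the roles of $x$ and $y$ exchanged. The slopes are inverted, and on
each $W_\mu$ the operator $z$ is replaced by $z^{-1}$. Hence
$\delta(L^T)=\delta(L)$ and $\Psi(L^T)=\Psi(L)^\dagger$. The sums $w(L)$
and $w(L^T)$ run over the same $k[[x,y]]$-modules $M$. By \eqref{uspec},
$$
w(L)[1-u]=\sum_Mt^{\dim L/M}(u)_{\dim M/(x,y)M},
$$
which is symmetric in $x$ and $y$. Therefore
\begin{equation}\label{transp}
\{\bw(L^T)\}=\{\bw(L)\}.
\end{equation}

Formula \eqref{transp} concerns a single linear form. The next lemma
allows us to recover the whole symmetric function from it.

\begin{lemma}\label{linear}
Fix a toric lattice $L$ with a single slope $\mu>0$, and fix $n'\geq0$.
There is a linear map on $\Lambda_{n'}$ which sends $w(L')$ to
$w(L\oplus L')$ for every toric lattice $L'$ of rank $n'$ whose slopes
are greater than $\mu$.
\end{lemma}

\begin{proof}
Let $V,V'$ be the ambient spaces of $L,L'$, with algebras $B,B'$. Let
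$M\subset V\oplus V'$ be a $y$-stable lattice, with projections
$M_1\subset V$ and $M_2\subset V'$. Consider the $\mu$-filtration $F(M)$ of
\S\ref{filt}. Its steps are stable under $z=y^d/x^m$, whose eigenvalues are
units on $V$ and non-units on $V'$. So $F(M)=F(M_1)\oplus F(M_2)$.

On $V$ we have $z^{-1}\in\cO[z]$, and therefore $F^j(M_1)=s^jBM_1$. On $V'$
the monomials defining $F^0$ lie in $B'$, and therefore
$B'F^0(M_2)=B'M_2$. Grouping the lattices by their filtrations, we get
$$
w(L\oplus L')=\sum_Ft^{\dim L'/F^0}\,w(s^\bullet L\oplus F),\qquad
w(L')=\sum_Ft^{\dim L'/F^0}\,w(F).
$$
Both sums run over the $\mu$-filtrations $F$ of $V'$ such that
$B'F^0=L'$ and $\gr F$ is generated in degree $0$.

The operator $y$ is nilpotent on $\gr F$. So $\gr F$ amounts to a
nilpotent representation of the cyclic quiver with $d$ vertices,
generated at the vertex $0$. It is thus isomorphic to
$\bigoplus_ik[x^{\pm1},y]/(y^{\nu_i})$, with generators in degree $0$, for
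a partition $\nu$ of $n'$. By Proposition~\ref{graded}, the two sums
take the form
$$
w(L\oplus L')=\sum_{|\nu|=n'}a_\nu(L')\,w_{L,\nu},\qquad
w(L')=\sum_{|\nu|=n'}a_\nu(L')\,w_\nu ,
$$
where the $a_\nu(L')$ are scalars, and $w_{L,\nu}$ and $w_\nu$ do not
depend on $L'$. We saw above that the $w(L')$ span $\Lambda_{n'}$. Hence
the $w_\nu$ span it too, and there are $\dim\Lambda_{n'}$ of them, so they
form a basis. The required map is $w_\nu\mapsto w_{L,\nu}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{newton}]
Let ${\rm A}(\mu)$ be the statement that
$$
\bw(L\oplus L')=\Psi(L)\,\bw(L')
$$
whenever $L$ has the single slope $\mu$ and all slopes of $L'$ are
greater than $\mu$. We allow $L'=0$, in which case $\bw(L')=1$. Let
${\rm B}(\mu)$ be the weaker statement obtained by applying $\{\cdot\}$ to
both sides. It is enough to prove ${\rm A}(\mu)$ for all $\mu\geq0$.

The difference $\delta(L\oplus L')-\delta(L')$ depends only on $L$ and
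the rank of $L'$. So by Lemma~\ref{linear}, for $\mu>0$ either statement
need only be checked for $L'$ of a single integer slope greater than
$\mu$, and we are free to choose that slope.

\smallskip
{\it Step 1: ${\rm A}(0)$ holds, and ${\rm A}(\mu)$ implies ${\rm A}(\mu+1)$.}
Let $L$ have slope $0$. Then every $y$-stable lattice in $V\oplus V'$ is
the direct sum of its projections, and $B_0=\cO[y]$. So
$w(L\oplus L')=H(W_0,y)\,w(L')$. Since $\delta(L\oplus L')=\delta(L')$, this
is ${\rm A}(0)$. The implication follows from \eqref{shear} and
\eqref{rules}. In particular, ${\rm A}(r)$ holds for all integers
$r\geq0$.

\smallskip
{\it Step 2: ${\rm B}(1/r)$ holds for all integers $r\geq2$.}
Let $L$ have slope $1/r$. We may assume that $L'$ has slope $1$. By
\eqref{transp} and Step 1,
$$
\{\bw(L\oplus L')\}=\{\bw(L'^T\oplus L^T)\}
=\{\Psi(L')^\dagger\Psi(L)^\dagger\cdot1\}
=\{\Psi(L)\Psi(L')\cdot1\}=\{\Psi(L)\bw(L')\}.
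$$

\smallskip
{\it Step 3: ${\rm A}(1/\mu)$ implies ${\rm A}(\mu)$.}
Choose an integer $r>\max(\mu,1/\mu)$. Let $L$ have slope $\mu$. We may
assume that $L'$ has slope $r$. Let $L''$ be any toric lattice of slope
$1/r$. The transposes of $L',L,L''$ have slopes $1/r<1/\mu<r$. Hence
\begin{align*}
\{\Psi(L'')\,\bw(L\oplus L')\}
&=\{\bw(L''\oplus L\oplus L')\}&&\text{by }{\rm B}(1/r)\\
&=\{\bw(L'^T\oplus L^T\oplus L''^T)\}&&\text{by \eqref{transp}}\\
&=\{\Psi(L')^\dagger\Psi(L)^\dagger\Psi(L'')^\dagger\cdot1\}
&&\text{by }{\rm B}(1/r),\ {\rm A}(1/\mu),\ {\rm A}(r)\\
&=\{\Psi(L'')\,\Psi(L)\,\bw(L')\}&&\text{by }{\rm A}(r).
\end{align*}
For $g\in\cS$ we have
$\{\Psi(L'')g\}=(g,\Gamma^r\rho H(W'',z))$, where $W''=L''/sL''$. As $L''$
varies, the functions $\Gamma^r\rho H(W'',z)$ span the symmetric
polynomials. So $\bw(L\oplus L')-\Psi(L)\bw(L')$ is orthogonal to all of
these, and hence is zero.

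\smallskip
Steps 1 and 3 and the Euclidean algorithm give ${\rm A}(\mu)$ for every
rational $\mu\geq0$.
\end{proof}

\subsection{Proof of Theorem \ref{main} and Corollary \ref{cor}}\label{final}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $V=\Omega[x^{-1}]$. Its slopes are those of the branches, and we
have $R=\cO[y]$ and $B=\prod_{\mu,\zeta}R_{\mu,\zeta}\subset\tilde R$. An
$R$-submodule $M\subset\Omega$ is standard exactly when $L=BM$ is a
direct sum of standard modules $L_{\mu,\zeta}$ over the rings
$R_{\mu,\zeta}$. Hence
$$
f_R=\sum_Lt^{\dim\Omega/L}\,w(L).
$$
For each of these $L$ we have $\delta(L)=\delta$ and
$$
H(W_\mu,z)=\prod_\zeta H(L_{\mu,\zeta}/sL_{\mu,\zeta},z-\zeta).
$$
Now apply Theorem~\ref{newton} and sum over the $L_{\mu,\zeta}$, using
that each $\Phi_\mu$ is linear.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
We first check that the recursion stops. The ideal $\fm B$ is principal,
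so $B\neq R$ when $R$ is singular. Thus $\dim\tilde R/R$ drops at each
step until $R$ is smooth. After at most one more step, $x$ is a
uniformizer. Then $\Omega=\cO^c$ is the only standard module and $y$ acts
by zero on $\Omega/x\Omega$. In this case
\begin{equation}\label{base}
f_R=\tilde H_{(c)}(X;q,t),\qquad \rho f_R=(t)_c\,P_{(c)},\qquad
\{\rho f_R\}=(t^N)_c .
\end{equation}

(i) Take $N$ at least the degree of $f_R$, so that $\rho f_R$ determines
$f_R$. By Theorem~\ref{main} and \eqref{base}, each coefficient of $f_R$
is the value of a rational function of $q$ and $t$ that depends only on
the tree and the ranks. Extending $k$ does not change the tree. So for
infinitely many integers $q$, this function is a polynomial in $t$ of
bounded degree with integer coefficients. It follows that it lies in
$\Q(q)[t]$. A rational function of $q$ that takes integer values at
infinitely many integers is a polynomial, and (i) follows.

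(ii) Let $b=1$ and choose $x$ of minimal order. The tree is then a
sequence of slopes. For an integer $r$, the rules \eqref{rules} give
$$
\Phi_r\big(\Phi_\mu(g)\cdot1\big)\cdot1=\Gamma^r\Phi_\mu(g)\cdot1=\Phi_{\mu+r}(g)\cdot1 .
$$
So we may delete each integer slope and add it to the slope that follows.
The remaining slopes $m_1/d_1,\dots,m_l/d_l$ give the Newton pairs
$(d_i,m_i)$ of $R$. In any characteristic, these pairs and the semigroup
of $R$ determine each other by the same rules as over the complex
numbers \cite{campillo}. Put
$$
J_N:=\frac1{\{P_{(c)}\}}
\Big\{\Phi_{m_1/d_1}\Big(\cdots\Phi_{m_{l-1}/d_{l-1}}
\big(\Phi_{m_l/d_l}(P_{(c)})\cdot1\big)\cdot1\cdots\Big)\cdot1\Big\}.
$$
By Theorem~\ref{main}, \eqref{hook} and \eqref{base}, the polynomial
$\cH^{\rm mot}_{R,c}(t,-t^N)$ equals $J_N$ times a power of $q$.

Up to a monomial in fractional powers of $q$ and $t$, the expression
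$J_N$ is by definition the DAHA--Jones polynomial of type $A_{N-1}$ of the
iterated torus knot \cite[\S2]{CD}. (Passing from $\GL_N$ to $A_{N-1}$
only affects the monomial, since every function involved is
homogeneous.) The superpolynomial $\cH^{\rm DAHA}_{R,c}$ is defined by
requiring that its value at $a=-t^N$, for all large $N$, be this
polynomial rescaled by a monomial to have constant term $1$.

The only standard module of colength zero is $\Omega$. So
$\cH^{\rm mot}_{R,c}(t,-t^N)$ lies in $1+t\,\Q[q,t]$ and is already
normalized in this way. The two sides of Conjecture~\ref{conj} therefore
agree for infinitely many values of $a$, and so they are equal.
\end{proof}

\section{Examples}

{\it Example 1.} \ In degree two, in terms of Schur functions,
$$
\tn s_{(2)}=(1+qt)\,s_{(2)}+q\,s_{(1,1)},\qquad \tn s_{(1,1)}=-t\,s_{(2)}.
$$
The zero operator on $k^2$ has $H_0=s_{(2)}+q\,s_{(1,1)}$, which is fixed
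by $\tn$. For the node with $c_1=c_2=1$, Theorem~\ref{blow} gives
$$
f_R=\tn p_1^2=H_0+(q-1)t\,s_{(2)}.
$$
The two terms correspond to $\tilde R$ and to the $q-1$ standard modules
of colength one. Similarly, for $y^2=x^{2g+1}$ we get
$f_R=\tn^gs_{(2)}$, and hence
$$
\cH^{\rm mot}_{R,1}=(1+aq)\sum_{i=0}^{g-1}(qt)^i+(qt)^g .
$$
For $g=1$ this is $1+qt+aq$, the superpolynomial of the trefoil.

\bigskip\noindent
{\it Example 2.} \ Let $R$ be given by $y^d=x^m$ with $d$ and $m$ coprime.
In rank $c$, Theorem~\ref{main} reads
$$
\rho f_R=q^{c(cdm-d-m+1)/2}\,(t)_c\,\Phi_{m/d}(P_{(c)})\cdot1 .
$$
For $c=1$, the proof of Proposition~\ref{graded} writes $f_R$ as a sum over
flagged semimodules of the semigroup generated by $d$ and $m$. The
resulting identity is the rational shuffle theorem \cite{toric} in the
geometric form of \cite{hikita}.

\bigskip\noindent
{\it Example 3.} \ Let $x=\sigma^4$, $y=\sigma^6+\sigma^7$ and $c=1$. The
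slope is $3/2$, and the new coordinates are $y/x=\sigma^2+\sigma^3$ and
$y^2/x^3-1=2\sigma+\sigma^2$. In odd characteristic the next slope is
$1/2$, and
$$
\rho f_R=q^8(1-t)\,\Phi_{3/2}\big(\Phi_{1/2}(p_1)\cdot1\big)\cdot1 .
$$
In characteristic $2$ the next slopes are $1$ and $1/2$, and
$$
\rho f_R=q^9(1-t)\,\Phi_{3/2}\big(\Phi_{3/2}(p_1)\cdot1\big)\cdot1 .
$$
This reflects the change of the semigroup from $\langle4,6,13\rangle$ to
$\langle4,6,15\rangle$. At a prime of bad reduction the count is thus
the superpolynomial of a different knot.

\end{document}
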